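\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}

\begin{document}

\title[Periodic orbits in the restricted three-body problem]{Infinitely many periodic orbits in the restricted three-body problem for every mass ratio and almost every negative energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar circular restricted three-body problem with an arbitrary mass ratio and prove that almost every negative energy level carries infinitely many periodic orbits and an orbit homoclinic to infinity. We also find infinitely many periodic orbits on every level of energy at least $6/5$, and in the unbounded component of every level below the second critical value.
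\end{abstract}

\maketitle

\section{Introduction}

Let $\mu\in(0,1/2]$ and let two primaries of masses $m_1=1-\mu$ and $m_2=\mu$ sit at the points $q_1=-\mu$ and $q_2=1-\mu$ of a complex plane rotating with unit angular velocity. The \textit{planar circular restricted three-body problem} is the system with Lagrangian
\[
L(q,\dot q)=\tfrac12|\dot q+iq|^2+U(q),\qquad U(q)=\frac{m_1}{|q-q_1|}+\frac{m_2}{|q-q_2|}.
\]
It preserves the energy
\[
E(q,\dot q)=\tfrac12|\dot q|^2-\Omega(q),\qquad \Omega(q)=\tfrac12|q|^2+U(q),
\]
and $-2E$ is the Jacobi constant. As is customary, orbits are continued through collisions with the primaries by regularization. The critical values of $E$ lie in $[-2,-11/8]$, and the second one is $k_2:=-\min\{\Omega(x)\mid x>q_2\}$.

Poincar\'e obtained periodic orbits for small $\mu$ by continuation. He formulated his last geometric theorem \cite{Poi12} in order to learn what happens for larger masses. We address the resulting problem of finding infinitely many periodic orbits of prescribed energy when no parameter is small.

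\begin{theorem}\label{main}
For every mass ratio, the level $E^{-1}(k)$ carries infinitely many geometrically distinct periodic orbits
\begin{enumerate}
\item for almost every $k<0$;
\item for every $k<k_2$, in which case they can be found in the unbounded component of the level and have no collisions;
\item for every $k\geq 6/5$.
\end{enumerate}
\end{theorem}

Part (1) covers almost all energies between the critical values and zero, where the level is connected and the particle can reach both primaries as well as infinity. It follows from a more precise result. Let $z=e^{it}q$ be the position in the inertial frame. An orbit is \textit{doubly parabolic}, or homoclinic to infinity, if $|z|\to\infty$ and $\dot z\to0$ both for $t\to+\infty$ and for $t\to-\infty$.

\begin{theorem}\label{comet}
Fix any mass ratio. For almost every $k<0$ there are periodic orbits $\gamma_n$ of energy $k$ and period $T_n$, indexed by an infinite subset of $\N$, such that
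\[
T_n=2\pi n+O(1),\qquad \max_{\gamma_n}|q|=(2+o(1))\,n^{2/3}.
\]
Moreover, there is a doubly parabolic orbit of energy $k$.
\end{theorem}

Earlier results of this kind restrict the parameters. Infinitely many periodic orbits near a primary were found by Birkhoff \cite{Bir15} for small $\mu$ and by Conley \cite{Con63} for very negative $k$. Bolotin and MacKay \cite{BM00} treated $-3/2<k<\sqrt2$ for small $\mu$. Below the first critical value the bounded components are of contact type \cite{AFKP12}, so that they carry two or infinitely many periodic orbits \cite{CHHL23}. Liu and Salom\~ao \cite{LS25} obtained infinitely many for $\mu$ close to $1/2$ and $k$ slightly above that value; see \cite{LS26} for small $\mu$. For obstructions to the contact property at higher negative energies we refer to \cite{Nic21}.

Doubly parabolic orbits are the intersections of McGehee's invariant manifolds of infinity \cite{McG73}, and transverse intersections produce infinitely many periodic orbits. They were found by Llibre and Sim\'o \cite{LS80} for small $\mu$ and very negative $k$, and by Guardia, Mart\'in and Seara \cite{GMS16} for all $\mu$ and very negative $k$. The Sun--Jupiter system at $k=-1$ is treated with computer assistance in \cite{CGMSZ22}. As far as we know, for an arbitrary mass ratio the literature gives the conclusions of Theorems \ref{main} and \ref{comet} only when $|k|$ is large. The work closest to ours in spirit is that of Paradela and Terracini \cite{PT22} on a different model, the restricted isosceles problem. They find homoclinics to infinity for almost every angular momentum by a minimax argument and Struwe's monotonicity method.

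Our proof follows the scheme which Asselle and Benedetti \cite{AB15}, building on \cite{AMP15,AMMP17}, use for oscillating magnetic fields on closed surfaces. One starts from a local minimizer of the free-period action whose iterates are again local minimizers. At subcritical energies each iterate is homotopic to loops of lower action, and this gives a sequence of mountain passes. Struwe's argument \cite{Str90} shows that they are attained at almost every energy.

The Coriolis force is a magnetic field, and after regularization our configuration space is a cylinder. The local minimizer is supplied by a particle \textit{at rest at infinity} in the inertial frame, which in the rotating frame turns around the primaries with period $2\pi$. We show in Section \ref{sec:min} that its $n$-th iterate is surrounded by a barrier of height $3\pi n^{1/3}+O(1)$. The lower valley exists for every $k<0$, because the cylinder has a second end. In Section \ref{sec:minmax} we construct paths which cross the barrier at the same height, up to a bounded error. This sharp estimate replaces the study of iterated critical points in \cite{AB15}. Combined with monotonicity in the variable $-1/k$, it bounds $T_n-2\pi n$, and the doubly parabolic orbit arises as a limit of the $\gamma_n$. Part (2) of Theorem \ref{main} rests on an a priori bound proved in Section \ref{sec:bound}. In part (3) the orbits are told apart by the sublinear growth of their action, an idea of Bangert and Hingston \cite{BH84}.

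We close by listing what is not proved. The energies in $[0,6/5)$ and a null set in $[k_2,0)$ are left open. For $k\geq k_2$ our orbits may contain regularized collisions. Finally, we make no claim about the transversality of the doubly parabolic orbit.

\section{Preliminaries}\label{sec:pre}

In the proof of Theorem \ref{main}(2) we will alter the potential near the primaries. Therefore, in Sections \ref{sec:pre}, \ref{sec:pal}, \ref{sec:min} and \ref{sec:minmax} we allow $U$ to be multiplied by a smooth function $\psi:\C\to(0,1]$ equal to $1$ on $\{|q|\geq2\}$, and we call the product $U$ again. Throughout, $J$ is a compact interval of energies not containing $0$. Unless stated otherwise, $C$ denotes constants depending only on $U$ and $J$.

Write $r=|q|$ and $V=-q\cdot\nabla U$. For $r\geq2$ we have
\begin{equation}\label{far}
U\geq\frac1{r+1},\qquad \Big|U-\frac1r\Big|\leq\frac2{r^2},\qquad \Big|\nabla U+\frac q{r^3}\Big|\leq\frac C{r^3}.
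\end{equation}
In particular $U\geq 1/(r+d_0)$ on the whole plane for some $d_0\geq1$, and $d_0=1$ will do if $\psi\equiv1$. Let $\varphi=\arg z$, $\ell=r^2\dot\varphi$ and $h=\frac12|\dot z|^2-U$. An orbit of energy $k$ satisfies
\begin{equation}\label{newton}
\ddot z=e^{it}\nabla U(q),\qquad h-\ell=k,\qquad \frac{d^2}{dt^2}\frac{r^2}2=|\dot z|^2-V.
\end{equation}

We use the Thiele--Burrau regularization \cite[Chapter 3]{Sze67}. Let $Z=\C/2\pi i\Z$, with coordinate $w=\xi+i\eta$, and let
\[
\Phi:Z\to\C,\qquad \Phi(w)=q_0+\tfrac12\cosh w,\qquad q_0=\tfrac12-\mu .
\]
This is a double cover branched over the primaries. It maps both the \textit{upper sheet} $\{\xi>0\}$ and the \textit{lower sheet} $\{\xi<0\}$ diffeomorphically onto the complement of the segment $[q_1,q_2]$. The distances $r_{1,2}=\frac12(\cosh\xi\pm\cos\eta)$ from the primaries are smooth on $Z$. So are
\[
\rho:=|\Phi_w|^2=r_1r_2,\qquad W:=\rho U=\psi\,(m_1r_2+m_2r_1),\qquad A:=i\Phi\overline{\Phi_w}.
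\]
Since $r_1+r_2\geq1$, we have $W\geq m$ for a constant $m>0$. If $q=\Phi(w)$, $dt=\rho\,ds$ and $w'=dw/ds$, then $(L+k)\,dt=\mathcal L_k\,ds$, where
\[
\mathcal L_k(w,w')=\tfrac12|w'+A(w)|^2+W(w)+k\rho(w).
\]
The regularized orbits of energy $k$ are the projections of the zero-energy solutions of $\mathcal L_k$, and each has at most two lifts. At a collision $|w'|^2=2W>0$, so collisions are isolated.

Let $\T=\mathbb R/\Z$ and $\Lambda=H^1(\T,Z)\times(0,+\infty)$, with the product metric. We identify $\gamma=(x,\tau)\in\Lambda$ with the loop $w(s)=x(s/\tau)$. For $n\in\Z$, let $\Lambda_n$ be the component of loops along which $\eta$ changes by $-2\pi n$. For $\gamma\in\Lambda_n$ set
\begin{gather*}
K(\gamma)=\int_0^\tau\Big(\tfrac12|w'+A|^2+W\Big)ds,\qquad T(\gamma)=\int_0^\tau\rho\,ds,\\
S_k(\gamma)=K(\gamma)+k\,\big(T(\gamma)-2\pi n\big).
\end{gather*}
Up to the constant $2\pi nk$, the smooth functional $S_k$ is the free-period action of $\mathcal L_k$. Hence its critical points correspond to the periodic orbits of energy $k$ \cite{Abb13}, and $T$ is their period in physical time. Moreover, $S_k$ is additive under the concatenation $*$ of loops with a common base point. Concatenation is continuous, even when one factor is a constant loop whose duration decreases to zero.

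Along any loop, $z=e^{it}\Phi(w)$ satisfies $z'=e^{it}\Phi_w\,(w'+A)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{osc}
\max r-\min r\leq\int_0^\tau|z'|\,ds\leq\sqrt{2KT}.
\end{equation}
If the loop has finitely many collisions, then $K=\int_0^T(\frac12|\dot z|^2+U)\,dt$. A loop $\gamma\in\Lambda_n$ with $\min r>q_2$ lies on one sheet. The increment $\Theta$ of $\varphi$ along it satisfies
\begin{equation}\label{theta}
\Theta=\begin{cases}T-2\pi n&\text{on the upper sheet,}\\ T+2\pi n&\text{on the lower sheet,}\end{cases}
\qquad |\Theta|\,\min r\leq\sqrt{2KT}.
\end{equation}

\begin{lemma}\label{core}
If $R$ is large enough, every periodic orbit with energy in $J$ meets the disc $\{r\leq R\}$.
\end{lemma}

\begin{proof}
Suppose that $r>R$ along a periodic orbit, and let $r$ be minimal at $t=0$. At this instant \eqref{far} and \eqref{newton} give $\ell^2/r^2=|\dot z|^2\geq V\geq 1/(2r)$, so that $|\ell(0)|\geq\sqrt{R/2}$. Since $\ell=h-k$ is bounded from below independently of $R$, for large $R$ we get $\ell(0)>0$ and then $h(0)\geq2$. As long as $h\geq1$ we have $|\dot z|^2-V=2h+2U-V\geq2$, and hence $r^2\geq R^2+2t^2$. By \eqref{far}, $|\dot h|=|\dot\ell|\leq C/r^2$, so $h$ changes by at most $C/R<1$ during this time. Thus $h>1$ for all $t\geq0$ and $r\to\infty$, which is absurd.
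\end{proof}

The next lemma is a radial version of Gordon's estimate for the Kepler action \cite{Gor77}. For $0<y\leq2a$ set $v(y)=\sqrt{2/y-1/a}$. We have $\int_0^{2a}v\,dy=\pi\sqrt a$ and $v\leq\sqrt{2/y}$, whence
\begin{equation}\label{vint}
\int_{y_0}^{2a}v\,dy\geq\pi\sqrt a-2\sqrt{2y_0}\qquad\text{for }0<y_0\leq 2a .
\end{equation}

\begin{lemma}\label{gordon}
Let $y$ be a positive, absolutely continuous, $T$-periodic function with $\max y=2a$. Then
\[
\int_0^T\Big(\frac{\dot y^2}2+\frac1y\Big)dt\ \geq\ \frac T{2a}+2\pi\sqrt a-4\sqrt{2\min y}.
\]
\end{lemma}

\begin{proof}
The integrand equals $\frac1{2a}+\frac12\dot y^2+\frac12v(y)^2\geq\frac1{2a}+v(y)|\dot y|$, and $y$ covers the interval $[\min y,2a]$ at least twice. Now apply \eqref{vint}.
\end{proof}

By the inequality between arithmetic and geometric means, for all $a,T>0$,
\begin{equation}\label{amgm}
\frac T{2a}+2\pi\sqrt a\ \geq\ 3\pi\Big(\frac T{2\pi}\Big)^{1/3}.
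\end{equation}
Applying the two lemmas with $y=r+d_0$ and $2a=\max y$, we see that every periodic orbit with energy in $J$ satisfies
\begin{equation}\label{lowK}
K\ \geq\ \frac T{2a}+2\pi\sqrt a-C\ \geq\ 3\pi\Big(\frac T{2\pi}\Big)^{1/3}-C.
\end{equation}

\section{The Palais-Smale condition for \texorpdfstring{$S_k$}{S}}\label{sec:pal}

Palais-Smale sequences can fail to converge because their period diverges or because they escape to infinity. Here we remove the second possibility by a penalization. Fix a smooth convex function $\chi\geq0$ which vanishes exactly on $(-\infty,0]$, and set $Q_b(q)=\chi(|q|-b)$ for $b\geq2$. By convexity, $Q_b\leq q\cdot\nabla Q_b$. Let $K^b\geq K$ and $S^b_k\geq S_k$ be the functionals obtained by replacing $U$ with $U+Q_b$. For $n\geq1$ and $B>0$ put
\[
\mathcal B=\big\{\gamma\in\Lambda_n\ \big|\ K^b(\gamma)\leq B,\ T(\gamma)\leq B\big\}.
\]
If $\gamma\in\mathcal B$ and $\max r$ is large in terms of $B$, then \eqref{osc} and \eqref{theta} give
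\begin{equation}\label{farloop}
\min r\geq\max r-\sqrt2B,\qquad|\Theta|\leq\frac{\sqrt2B}{\min r}\leq1.
\end{equation}
Such a loop lies on the upper sheet and has $T\geq2\pi n-1\geq1$.

\begin{lemma}\label{ps}
The loops in $\mathcal B$ lie in a compact subset of $Z$. On $\mathcal B$ the quantities $\tau$, $1/\tau$ and $\|\dot x\|_{L^2}$ are bounded. Every sequence in $\mathcal B$ along which $dS_k^b\to0$ has a convergent subsequence.
\end{lemma}

\begin{proof}
A loop as in \eqref{farloop} has $K^b\geq\chi(\min r-b)$. As $\chi$ is unbounded, $\max r$ is bounded on $\mathcal B$. Next, $m\tau\leq B$, and $\int|w'|^2ds\leq4B+2\tau\max|A|^2$ is bounded. The remaining bounds follow from
\[
(2\pi n)^2\leq\|\dot x\|_{L^2}^2=\tau\int_0^\tau|w'|^2ds .
\]
Given a sequence $(x_j,\tau_j)$ as in the statement, we may thus assume that $\tau_j\to\tau>0$ and that $x_j\to x$ uniformly and weakly in $H^1$. Evaluating $dS_k^b$ on $(x_j-x,0)$ yields $\int\dot x_j\cdot(\dot x_j-\dot x)\to0$, so the convergence is strong.
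\end{proof}

In particular $\mathcal B$ is complete, and $dK^b$ and $dT$ are bounded on it.

\begin{lemma}\label{unpen}
Fix $n\geq1$ and $B>0$. If $b$ is large enough and $k\in J$, every critical point of $S^b_k$ in $\mathcal B$ with $S_k^b\geq1$ lies in $\{r<b\}$. It is therefore a critical point of $S_k$, at which $K=K^b$.
\end{lemma}

\begin{proof}
If $\max r\geq b$, then \eqref{farloop} applies. Integrating the last identity in \eqref{newton}, for the potential $U+Q_b$, we get $\int(|\dot z|^2+q\cdot\nabla Q_b)\,dt=\int V\,dt$. Hence $K^b\leq\int(U+V)\,dt=O(1/b)$. Since also $\Theta=O(1/b)$, we find $S_k^b=K^b+k\Theta<1$ for large $b$.
\end{proof}

\section{The local minimizer at infinity}\label{sec:min}

For $\varrho\geq2$ let $\alpha_\varrho\in\Lambda_1$ be the lift to the upper sheet of $q(t)=\varrho e^{-it}$, $0\leq t\leq2\pi$. It describes a particle at rest in the inertial frame. By \eqref{far}, its iterates satisfy
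\begin{equation}\label{alpha}
0<S_k(\alpha_\varrho^n)=K(\alpha^n_\varrho)\leq2\pi n\Big(\frac1\varrho+\frac2{\varrho^2}\Big)\leq\frac{4\pi n}\varrho .
\end{equation}
Let $\mathcal U_n\subset\Lambda_n$ be the open set of loops on the upper sheet with $\min r>R$. The following lemma says that $\alpha_\infty^n$ behaves like a strict local minimizer of action zero.

\begin{lemma}\label{barrier}
If $R$ is large enough, then for all $k\in J$ and $n\geq1$
\[
S_k>0\ \text{ on }\mathcal U_n,\qquad S_k\geq3\pi n^{1/3}-C\ \text{ on }\partial\mathcal U_n .
\]
\end{lemma}

\begin{proof}
Let $k_*=1+\max_J|k|$, $d=1+2k_*^2$ and $R\geq d$. If $r\geq R$ and $|k'|\leq k_*$, then
\[
\tfrac12r^2\dot\varphi^2+k'\dot\varphi+U\geq\frac1{r+1}-\frac{k_*^2}{2r^2}\geq\frac1{r+d}.
\]
Given a loop in the closure of $\mathcal U_n$, we apply this with $y=r+d$, $2a=\max y$ and $k'=k+\frac1{2a}$. We obtain
\[
S_k=K+k'\Theta-\frac\Theta{2a}\geq\int_0^T\Big(\frac{\dot y^2}2+\frac1y\Big)dt-\frac\Theta{2a}.
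\]
As $T-\Theta=2\pi n$, the right-hand side is at least $\pi n/a>0$. On $\partial\mathcal U_n$ we have $\min y=R+d$. There Lemma \ref{gordon} and \eqref{amgm} give
$S_k\geq\pi n/a+2\pi\sqrt a-C\geq3\pi n^{1/3}-C$.
\end{proof}

From now on $R$ is a fixed number, depending only on $U$ and $J$, for which Lemmas \ref{core} and \ref{barrier} hold. We next exhibit loops of negative action.

\begin{lemma}\label{valley}
\begin{enumerate}
\item If $J\subset(-\infty,0)$, every point of $Z$ is the base point of a loop $\nu\in\Lambda_0$ with $S_k(\nu)\leq-1$ for all $k\in J$.
\item If $\psi\equiv1$ and $k\geq6/5$, there is $\beta\in\Lambda_1$ with $S_k(\beta)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lift $\bar\alpha_\varrho$ of the same circle to the lower sheet belongs to $\Lambda_{-1}$. We have
\[
S_k(\alpha_\varrho)+S_k(\bar\alpha_\varrho)=2K(\alpha_\varrho)+4\pi k,
\]
which is negative on $J$ for large $\varrho$. Join the given point to both loops by fixed paths. Then take for $\nu$ the loop which goes $j$ times around $\alpha_\varrho$ and $j$ times around $\bar\alpha_\varrho$, with $j$ large.

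(2) Let $\beta$ be the loop $w(s)=-iks$, $0\leq s\leq2\pi/k$, which covers the segment between the primaries. Along it $\Phi=q_0+\frac12\cos\eta$, $\rho=\frac14\sin^2\eta$, and $A=\frac12\Phi\sin\eta$ is real. Thus $|w'+A|^2=k^2+\rho\Phi^2$. The mean values of $\rho$, $W$ and $\rho\Phi^2$ are $\frac18$, $\frac12$ and $\frac18q_0^2+\frac1{128}\leq\frac5{128}$. Therefore
\[
S_k(\beta)\leq\frac\pi k\Big(1+\frac5{128}+\frac k4-k^2\Big)<0 .\qedhere
\]
\end{proof}

\section{A period bound below the second critical value}\label{sec:bound}

In this section $\psi\equiv1$, and $U(r)$, $V(r)$, $\Omega(r)$ denote values at the point $r$ of the positive real axis. On $(q_2,+\infty)$ the function $\Omega$ is strictly convex. It has a minimum point $x_2<2$, and $\Omega(x_2)=-k_2$. For $r>q_2$ we expand in Legendre polynomials:
\[
U(q)=\sum_{l\geq0}\frac{a_lP_l(\cos\arg q)}{r^{l+1}},\qquad V(q)=\sum_{l\geq0}(l+1)\frac{a_lP_l(\cos\arg q)}{r^{l+1}}.
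\]
Here $a_0=1$, and $a_l=\mu(1-\mu)\big[(1-\mu)^{l-1}-(-\mu)^{l-1}\big]\geq0$ for $l\geq1$. Since $P_l\leq P_l(1)=1$, for every $\sigma\leq1$ we get
\begin{equation}\label{axis}
U(q)\leq U(r)\leq V(r),\qquad 2\sigma U(q)-V(q)\geq2\sigma U(r)-V(r).
\end{equation}
In particular, no orbit with energy below $k_2$ meets the circle $\{r=x_2\}$.

\begin{proposition}\label{apriori}
Let $J\subset(-\infty,k_2)$ and $n\geq1$. Every periodic orbit $\gamma\in\Lambda_n$ which has energy $k\in J$ and lies in $\{r>x_2\}$ satisfies $K(\gamma)\leq C\,S_k(\gamma)$.
\end{proposition}

\begin{proof}
By \eqref{newton} we have $\int|\dot z|^2dt=\int V\,dt$. Since $k<0$, this identity and \eqref{theta} give
\[
S_k\geq K+k\Theta=\int_0^TG\,dt,\qquad G:=|\dot z|^2+U-\tfrac12V+k\dot\varphi .
\]
The ratio $V/U$ is bounded on $\{r\geq x_2\}$, so that $K\leq C\int U\,dt$. It is thus enough to prove that $G/U$ has a positive lower bound on the set of states with $E=k\in J$ and $r>x_2$.

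On this set $\ell\geq-U-k>0$, because $U(q)\leq U(x_2)<-k_2$. So $\sigma:=1-\dot\varphi<1$. Substituting $k=h-r^2\dot\varphi$ we find $G=\dot r^2+U-\frac12V+h\dot\varphi$, and hence
\begin{equation}\label{G}
2G\geq r^2(1-\sigma)^3+2\sigma U(q)-V(q).
\end{equation}
For $r\to\infty$ we have $2U-V=(1+o(1))U$ and $\min_{y\geq0}(r^2y^3-2Uy)=o(U)$. Thus $G\geq U/4$ when $r$ is large. The remaining states form a compact set, so we only need to show that $G>0$.

Put $p=V(r)/r^2$ and $\kappa=V(r)/U(r)\geq1$. We have $0<p<1$, since $\Omega$ has positive derivative at $r$. By \eqref{axis} and \eqref{G} it suffices to prove
\begin{equation}\label{goal}
p\,(1-2\sigma/\kappa)<(1-\sigma)^3 .
\end{equation}
For $\sigma\leq0$ this follows from $1-2\sigma/\kappa\leq1-3\sigma\leq(1-\sigma)^3$. For $2\sigma\geq\kappa$ it is obvious. Assume then that $0<2\sigma<\kappa$.

On $(q_2,+\infty)$ the Cauchy--Schwarz inequality gives $2U_x^2\leq UU_{xx}$, which means that $1/U$ is concave. Writing $x_2=(1-\delta)r$, we deduce $0<U(r)/U(x_2)\leq1-\kappa\delta$. Equivalently,
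\[
U(x_2)-U(r)\geq \frac{V(r)\,\delta}{1-\kappa\delta}.
\]
Now $r^2\sigma^2\leq|\dot q|^2=2(\Omega(q)+k)\leq2(\Omega(r)-\Omega(x_2))$. Using also $p/(1-\kappa\delta)\geq2\sqrt p-(1-\kappa\delta)$, we obtain
\[
\sigma^2\leq2\delta-\delta^2-\frac{2p\delta}{1-\kappa\delta}<4\delta(1-\sqrt p)-2\kappa\delta^2\leq\frac2\kappa(1-\sqrt p)^2 .
\]
So $\sqrt p<1-\sigma\sqrt{\kappa/2}$. Two applications of the inequality between arithmetic and geometric means give
\[
p\Big(1-\frac{2\sigma}\kappa\Big)<\Big(1-\sigma\sqrt{\frac\kappa2}\Big)^2\Big(1-\frac{2\sigma}\kappa\Big)\leq\Big(1-\frac\sigma3\Big(2\sqrt{\frac\kappa2}+\frac2\kappa\Big)\Big)^3\leq(1-\sigma)^3,
\]
which is \eqref{goal}.
\end{proof}

\section{The minimax values}\label{sec:minmax}

We call a path $u:[0,1]\to\Lambda_n$ \textit{admissible} if $u(0)\in\mathcal U_n$ and, for all $k\in J$, we have $S_k(u(0))\leq1$ and $S_k(u(1))<0$. Both constructions below end with Bangert's device of moving one loop at a time \cite{Ban80}.

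\begin{lemma}\label{paths}
\begin{enumerate}
\item If $J\subset(-\infty,0)$, then for all large $n$ there is an admissible path $u_n$ in $\Lambda_n$ along which $S_k\leq3\pi n^{1/3}+C$ for all $k\in J$.
\item If $\psi\equiv1$, $J=\{k\}$ with $k\geq6/5$, and $\varepsilon>0$, then for infinitely many $n$ there is an admissible path $u_n$ in $\Lambda_n$ along which $S_k\leq\varepsilon n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we start at $\alpha^n_{4\pi n}$. For large $n$ this loop lies in $\mathcal U_n$, and $S_k\leq1$ there by \eqref{alpha}.

(1) Let $a=(n+1)^{2/3}$. The path has four stages. In the first we follow $\alpha_\varrho^n$ while $\varrho$ decreases to $a$. By \eqref{alpha}, $S_k\leq2\pi n^{1/3}+C$.

In the next two stages we prescribe $z$ and lift the loop $e^{-it}z$ to the upper sheet. We will have $\Theta\geq0$, so that $S_k\leq K$. In the second stage we take
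\[
z(t)=ae^{i\Theta t/T},\qquad 0\leq t\leq T=2\pi n+\Theta,
\]
with $\Theta$ increasing from $0$ to $2\pi$. By \eqref{far},
\[
K\leq\frac{a^2\Theta^2}{2T}+\frac Ta+\frac{2T}{a^2}\leq3\pi(n+1)^{1/3}+C.
\]
We have arrived at a circular solution of the Kepler problem $\ddot z=-z/|z|^3$, of period $2\pi(n+1)$. In the third stage we deform it through the counterclockwise Kepler ellipses of the same period, started at their pericenter, which moves along the real axis from $a$ to $2$. All of them have $\Theta=2\pi$, Kepler action $3T/2a=3\pi(n+1)^{1/3}$ and constant angular momentum $\ell\geq\sqrt2$. By \eqref{far}, $K$ differs from the Kepler action by at most $\int2r^{-2}dt=4\pi/\ell\leq C$.

The final loop $\gamma$ is based at a point of $Z$ which does not depend on $n$. Let $\nu$ be given by Lemma \ref{valley}(1) for this point. Fix a based homotopy $\nu_\theta$ from the constant loop of duration zero to $\nu$. Then $S_k(\nu_\theta)\leq C$. In the fourth stage we run through the loops $\gamma*\nu^j*\nu_\theta$ for $j=0,1,2,\dots$, whose action is at most $S_k(\gamma)-j+C$. We stop when $S_k<0$ for all $k\in J$.

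(2) Fix $\varrho\geq2$ with $4\pi/\varrho\leq\varepsilon/2$, and first shrink $\alpha^n_{4\pi n}$ to $\alpha_\varrho^n$. Join the base point of $\alpha_\varrho$ to a high iterate $\beta^j$ of the loop in Lemma \ref{valley}(2). This gives $\hat\beta\in\Lambda_j$ with $S_k(\hat\beta)<0$. As $\pi_1(Z)$ is abelian, there is a based homotopy $\nu_\theta$ from $\alpha_\varrho^j$ to $\hat\beta$. For $n=lj$ we run through
\[
\hat\beta^{\,i}*\nu_\theta*\alpha_\varrho^{j(l-i-1)},\qquad i=0,\dots,l-1 .
\]
The action is at most $\varepsilon n/2+\max_\theta|S_k(\nu_\theta)|$, which is less than $\varepsilon n$ for large $l$.
\end{proof}

Let $\mathcal P_n$ be the set of paths in $\Lambda_n$ with the same endpoints as $u_n$. For $b$ so large that all loops of $u_n$ lie in $\{r\leq b\}$, define
\[
c_{n,b}(k):=\inf_{u\in\mathcal P_n}\max S_k^b\circ u,\qquad k\in J.
\]
By Lemma \ref{barrier} every path in $\mathcal P_n$ ends outside $\mathcal U_n$, and so it meets $\partial\mathcal U_n$. Therefore
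\begin{equation}\label{cn}
3\pi n^{1/3}-C\leq c_{n,b}(k)\leq\max S_k\circ u_n .
\end{equation}
We only consider $n$ so large that the left-hand side is at least $2$.

For the rest of the section let $J\subset(-\infty,0)$, write $k=-1/\lambda$, and let $J'$ be the corresponding interval of values of $\lambda$. The functional
\[
I_\lambda:=\lambda S_k^b=\lambda K^b-(T-2\pi n)
\]
increases with $\lambda$. Hence so does $g_{n,b}(\lambda):=\lambda\,c_{n,b}(-1/\lambda)$. The next lemma is Struwe's argument \cite{Str90} (see also \cite{Jea99,Con06}), in the quantitative form that we need.

\begin{lemma}\label{struwe}
If $g_{n,b}$ has derivative $D$ at an interior point $\lambda$ of $J'$, then $S_k^b$ has a critical point in $\Lambda_n$ with $S_k^b=c_{n,b}(k)$ and $K^b\leq D+4$.
\end{lemma}

\begin{proof}
Write $I=I_\lambda$ and $g=g_{n,b}(\lambda)$. On the set
\[
\mathcal N_\delta=\big\{|I-g|\leq\delta,\ K^b\leq D+4\big\}\subset\Lambda_n
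\]
the period $T$ is bounded, so Lemma \ref{ps} applies. If the claim fails, there is $\delta>0$ such that $\|dI\|\geq\delta$ on $\mathcal N_\delta$ and $I<g-\delta$ at the endpoints of $u_n$. Choose a smooth function $\zeta:\Lambda_n\to[0,1]$ supported in $\mathcal N_\delta$ and equal to $1$ where $|I-g|\leq\delta/2$ and $K^b\leq D+7/2$. The flow $\phi_t$ of $-\zeta\nabla I$ is complete and preserves $\mathcal P_n$. Moreover, there is $t_0>0$ such that $K^b$ changes by at most $1/2$ along any flow segment of duration at most $t_0$.

For small $\varepsilon>0$ we find $u\in\mathcal P_n$ with $I_{\lambda+\varepsilon}\circ u\leq g+(D+2)\varepsilon$. The same bound holds for $I\circ u$. At the points of $u$ where $I\geq g-\varepsilon$ we have
\[
K^b=(I_{\lambda+\varepsilon}-I)/\varepsilon\leq D+3.
\]
Take $\varepsilon$ with $(D+3)\varepsilon<\min\{\delta/2,\delta^2t_0\}$. Suppose that a flow line issuing from $u$ had $I\geq g-\varepsilon$ up to time $t_0$. It would stay in $\{\zeta=1\}$, and $I$ would drop along it by at least $\delta^2t_0$, which is impossible. Thus $I\circ\phi_{t_0}\circ u<g-\varepsilon$, against the definition of $g$.
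\end{proof}

\begin{proposition}\label{orbits}
For every large $n$ there is a measurable function $D_n:J'\to[0,+\infty]$ such that
\[
\int_{J'}D_n\,d\lambda\leq3\pi n^{1/3}|J'|+C .
\]
For almost every $\lambda\in J'$ there is a periodic orbit $\gamma\in\Lambda_n$ of energy $k=-1/\lambda$ with
\[
|S_k(\gamma)-3\pi n^{1/3}|\leq C,\qquad K(\gamma)\leq D_n(\lambda)+5 .
\]
\end{proposition}

\begin{proof}
Let $b\to\infty$ through the integers and set $D_n=\liminf_b g_{n,b}'$, which is defined almost everywhere. By \eqref{cn} and Lemma \ref{paths}(1) we have $|g_{n,b}(\lambda)-3\pi n^{1/3}\lambda|\leq C$. The integral of $g'_{n,b}$ is at most the increment of $g_{n,b}$, so the first claim follows from Fatou's lemma.

In particular $D_n(\lambda)$ is finite for almost every $\lambda$. For such $\lambda$, Lemma \ref{struwe} gives critical points of $S_k^b$ at level $c_{n,b}(k)\geq2$, for arbitrarily large $b$, with $K^b\leq D_n(\lambda)+5$. They also satisfy $T\leq2\pi n+\lambda K^b$. These bounds do not depend on $b$, and we conclude by Lemma \ref{unpen}.
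\end{proof}

\section{Proof of the main theorems}\label{sec:fin}

We begin with Theorem \ref{comet}, which contains Theorem \ref{main}(1).

\begin{proof}[Proof of Theorem \ref{comet}]
Let $\psi\equiv1$. It is enough to treat almost every $k$ in a given compact interval $J\subset(-\infty,0)$.

\textit{The periodic orbits.} The orbits of Proposition \ref{orbits} satisfy
\begin{equation}\label{period}
T=2\pi n+\lambda(K-S_k).
\end{equation}
Hence $T\geq2\pi n-Cn^{1/3}$, and \eqref{lowK} yields $K\geq3\pi n^{1/3}-C$. It follows that $D_n\geq3\pi n^{1/3}-C$ almost everywhere. The functions $D_n-3\pi n^{1/3}$ are thus uniformly bounded from below, and their integrals are uniformly bounded from above. By Fatou's lemma their lower limit is finite almost everywhere.

So for almost every $k\in J$ there are orbits $\gamma_n\in\Lambda_n$, for infinitely many $n$, with $|K(\gamma_n)-3\pi n^{1/3}|\leq C$. From now on $k$ is fixed and $C$ may depend on it. By \eqref{period},
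\begin{equation}\label{sharp}
|T-2\pi n|\leq C,\qquad K\leq3\pi(T/2\pi)^{1/3}+C .
\end{equation}
Let $y=r+1$ and $2a=\max y$ along $\gamma_n$. By \eqref{lowK} and \eqref{sharp}, the ratio $\theta=a/n^{2/3}$ satisfies $1/\theta+2\sqrt\theta\leq3+o(1)$. This forces $\theta\to1$ and proves the first assertion.

\textit{The doubly parabolic orbit.} Along $\gamma_n$ we have
\[
f:=\tfrac12|\dot z|^2+U-\frac1{2a}\ \geq\ \tfrac12|\dot z|^2+\tfrac12v^2,\qquad v=v(y).
\]
By \eqref{sharp} and \eqref{amgm}, $\int_0^Tf\,dt\leq2\pi\sqrt a+C$. For large $n$, Lemma \ref{core} allows us to choose the origin of time and instants $0<t_1<t_2\leq T$ such that $r(0)=r(t_2)=R$, $r>R$ on $(0,t_2)$, and $y(t_1)=2a$. We use the inequality
\[
f\geq\pm v\dot r+\tfrac12\big|\dot z\mp vz/r\big|^2,
\]
with the upper signs on $[0,t_1]$ and the lower signs on $[t_1,t_2]$. On each of the two intervals the first term integrates to at least $\pi\sqrt a-C$, by \eqref{vint}. Therefore
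\begin{equation}\label{defect}
\int_0^{t_1}\Big|\dot z-\frac{vz}r\Big|^2dt+\int_{t_1}^{t_2}\Big|\dot z+\frac{vz}r\Big|^2dt+\int_{t_2}^Tf\,dt\leq C .
\end{equation}
Moreover $2a-1-R\leq\sqrt{2Kt_1}$, and the same holds with $t_2-t_1$ in place of $t_1$. So both $t_1$ and $t_2-t_1$ tend to infinity with $n$.

Consider the arc of $\gamma_n$ corresponding to $[t_2,T]$, which starts at $y=R+1$. We have $f\geq v|\dot y|$, and $v\geq y^{-1/2}$ for $y\leq a$. Hence \eqref{defect} shows that $y\leq C$ on this arc for large $n$. Then $f\geq U/2$ on it for large $n$, and $\int W\,ds=\int U\,dt\leq C$. Since $W\geq m$, these arcs have bounded duration in the time $s$, and they lie in a compact subset of $Z$. A subsequence of them converges to an arc of a regularized orbit $\gamma_\infty$ of energy $k$.

We follow $\gamma_\infty$ forward from the end of this arc, setting $t=0$ there. On $[0,t_1]$ the orbits $\gamma_n$ stay in $\{r\geq R\}$, where $|\ddot z|\leq1$. Hence they converge in $C^1_{\rm loc}([0,+\infty))$ to $\gamma_\infty$, which is defined for all $t\geq0$ and has $r\geq R$ for these times. By \eqref{defect} and Fatou's lemma,
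\[
e:=\dot z-\sqrt{\frac2{r+1}}\,\frac zr\ \in\ L^2(0,+\infty)
\]
along $\gamma_\infty$. Since $|\dot e|\leq C(1+|e|)$, the function $\log(1+|e|)$ is Lipschitz. It is also square integrable, so $e\to0$. Thus $\dot r=\sqrt{2/(r+1)}+o(1)$, which implies $r\to\infty$ and then $\dot z\to0$. The second integral in \eqref{defect} gives the same conclusion for $t\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $k$ be an interior point of a compact interval $J\subset(-\infty,k_2)$. By \eqref{axis} there is $x_*\in(q_2,x_2)$ such that $\Omega+\max J<0$ on the annulus $\{x_*\leq r\leq x_2\}$. Choose $\varepsilon\in(0,1)$ with $\frac12x_2^2+2\varepsilon+\max J<0$. Then choose $\psi$ equal to $\varepsilon$ on $\{r\leq x_*\}$ and to $1$ on $\{r\geq x_2\}$.

On the line $\{\operatorname{Re}q=q_0\}$ the original potential is at most $2$. So an orbit of the modified system with energy in $J$ either stays in $\{r>x_2\}$, or stays in $\{r<x_*\}$ and avoids this line. In the second case its lifts avoid $\{\eta=\pi/2\}$, and closed lifts are contractible. Hence the orbits which Proposition \ref{orbits} provides for the modified system lie in $\{r>x_2\}$, and they are orbits of the original problem.

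Fix a large $n$ and take such orbits in $\Lambda_n$ with energies $k_j\to k$. By Proposition \ref{apriori} and \eqref{period} they satisfy
\[
K\leq Cn^{1/3},\qquad|T-2\pi n|\leq Cn^{1/3}.
\]
By Lemma \ref{core} and \eqref{osc} they lie in a compact subset of $\{r\geq x_2\}$. A subsequence therefore converges to a periodic orbit of energy $k$ in $\{r>x_2\}$, which obeys the same two bounds. Since $T/(1+\max r)\leq K$, this orbit has $1+\max r\geq n^{2/3}/C$. Letting $n\to\infty$, we obtain infinitely many distinct orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\psi\equiv1$, $J=\{k\}$ and $\varepsilon>0$, and take a large $n$ as in Lemma \ref{paths}(2). Since $k>0$, both $K^b$ and $T$ are bounded on each sublevel of $S_k^b$ in $\Lambda_n$, by constants independent of $b$. By Lemma \ref{ps} these sublevels are complete and the Palais-Smale condition holds. The mountain pass theorem shows that $c_{n,b}(k)\in[2,\varepsilon n]$ is a critical value of $S_k^b$. Taking $b$ large and applying Lemma \ref{unpen}, we get a critical point $\gamma\in\Lambda_n$ of $S_k$ with
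\[
0<S_k(\gamma)/n\leq\varepsilon .
\]
The ratio $S_k/n$ does not change when a loop is iterated. If there were only finitely many periodic orbits of energy $k$, it would take finitely many values on the critical points in $\bigcup_{n\geq1}\Lambda_n$. This is impossible, because $\varepsilon$ is arbitrary.
\end{proof}

\end{document}
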